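\documentclass[a4paper]{amsart}

\usepackage[T1]{fontenc}
\usepackage{amssymb}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\ii}{\sqrt{-1}}
\newcommand{\ob}{\overline{1}}
\newcommand{\db}{\overline{\partial}_{b}}
\newcommand{\dc}{d^{c}_{\mathrm{CR}}}
\newcommand{\vol}{\,\theta \wedge d\theta}
\newcommand{\ip}[2]{\langle #1, #2 \rangle}
\newcommand{\norm}[1]{\lVert #1 \rVert}
\newcommand{\abs}[1]{\lvert #1 \rvert}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\DeclareMathOperator{\Scal}{Scal}
\DeclareMathOperator{\Ker}{Ker}
\DeclareMathOperator{\Ran}{Ran}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title[CR Paneitz operator and embeddability]{The CR Paneitz operator detects global and local embeddability}
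\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a closed strictly pseudoconvex CR three-manifold is embeddable if and only if its CR Paneitz operator is nonnegative; no curvature condition is needed. In the non-embeddable case, this operator has infinitely many negative eigenvalues and its range is not closed. The criterion also holds locally: nonnegativity near a point is equivalent to local embeddability at that point. Moreover, the CR pluriharmonic functions always have finite codimension in the space of smooth solutions, and this codimension can be arbitrarily large. As an application, we show that embeddability is preserved under uniform limits of CR structures.
\end{abstract}

\maketitle

\section{Introduction}

The sign of the CR Paneitz operator $P$ enters two central topics of three-dimensional CR geometry, the embedding problem \cite{CCY12} and the positive mass theorem \cite{CMY17}. Takeuchi \cite[Theorem 1.1]{Tak20} has proved that, on a closed embeddable strictly pseudoconvex CR three-manifold, $P$ is nonnegative and every real-valued smooth solution of $Pu=0$ is CR pluriharmonic. In the opposite direction, Chanillo, Chiu, and Yang \cite[Theorem 1.4]{CCY12} have derived embeddability from the nonnegativity of $P$ when the CR Yamabe constant is positive. Whether this last hypothesis can be dropped is asked in \cite[Section 1]{Tak20} and again in \cite[Problem 4.5]{Tak25}. Infinitely many negative eigenvalues have been found on the Rossi spheres \cite{Tak24} and on non-embeddable $\mathbb{T}^{2}$-invariant tori of positive scalar curvature \cite{HT26}, and the range of $P$ is not closed in these examples \cite{Tak26}. We show that every non-embeddable CR three-manifold behaves in this way.

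Functions are complex-valued unless otherwise stated. The \emph{Morse index} of $P$ on an open set $U$ is the supremum of the dimensions of the subspaces of $C^{\infty}_{c}(U)$ on which $\ip{Pu}{u}=\int (Pu)\overline{u}\vol$ is negative definite. On a closed manifold, it is the number of negative eigenvalues.

\begin{theorem}\label{thm:global}
For a closed strictly pseudoconvex CR manifold $(M,T^{1,0}M)$ of dimension three, the following are equivalent:
\begin{enumerate}
\item[(a)] $(M,T^{1,0}M)$ is embeddable;
\item[(b)] $P$ is nonnegative;
\item[(c)] $P$ has finite Morse index;
\item[(d)] there is $C\geq0$ such that $\ip{Pu}{u}\geq-C\norm{\db u}^{2}$ for all $u\in C^{\infty}(M)$;
\item[(e)] $P$ has closed range in $L^{2}(M)$.
\end{enumerate}
\end{theorem}

The implications from (a) to (b) and to (e) are due to Takeuchi \cite{Tak20} and Hsiao \cite{Hsi15} respectively. We use the former and do not reprove it. What is new is that each of (b)--(e) implies (a).

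Let us sketch the argument. The Bochner formula of \cite{CCY12} can be written as
\[
\ip{Pu}{u}=3\norm{\Box_{b}u}^{2}-\cE(\db u),
\]
where $\Box_{b}$ is the Kohn Laplacian and $\cE(\sigma)$ is the horizontal Dirichlet energy of a $(0,1)$-form $\sigma$ with potential $\Scal$. In \cite{CCY12,HT26}, the formula is applied to eigenfunctions of $\Box_{b}$ after discarding a derivative term of $\cE$, and this is why $\Scal>0$ is needed there. We keep that term. If $M$ is not embeddable, then $\Box_{b}$ has infinitely many small positive eigenvalues, and $\db$ sends the eigenfunctions to mutually orthogonal forms. By the compactness of the subelliptic Sobolev embedding, $\cE$ tends to infinity along any orthonormal sequence, whatever the curvature is. This produces the negative directions.

The compactness of $M$ turns out to be inessential. Recall that a smooth strictly pseudoconvex CR three-manifold need not be embeddable even locally \cite{Nir74,JT82}. The CR Paneitz operator decides this question as well.

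\begin{theorem}\label{thm:local}
Let $(M,T^{1,0}M)$ be a strictly pseudoconvex CR manifold of dimension three, not necessarily closed, and let $p\in M$. The following are equivalent:
\begin{enumerate}
\item[(a)] some neighborhood of $p$ has a smooth CR embedding into $\mathbb{C}^{2}$;
\item[(b)] $P$ is nonnegative on $C^{\infty}_{c}(U)$ for some neighborhood $U$ of $p$;
\item[(c)] $P$ has finite Morse index on some neighborhood of $p$;
\item[(d)] there are a neighborhood $U$ of $p$ and $C\geq0$ such that $\ip{Pu}{u}\geq-C\norm{\db u}^{2}$ for all $u\in C^{\infty}_{c}(U)$.
\end{enumerate}
\end{theorem}

Here the closed range criterion for embeddability is not available. Instead, we construct local solutions of $\db^{*}\tau=0$ by duality and take their quotients. Such solutions correspond to closed sections of the canonical bundle, whose relevance to local embedding is classical; see \cite{Jac87}. The peak functions that we use go back to Boutet de Monvel \cite{BdM75}.

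We next describe the spectrum of $P$ near zero, and find what remains of the statement on the kernel in \cite{Tak20} without embeddability. Let $\cO$ be the space of $L^{2}$ CR holomorphic functions, $\cP$ that of CR pluriharmonic functions, and $\mathcal{K}\supset\cP$ that of real-valued smooth solutions of $Pu=0$. Eigenvalues are always counted with multiplicity.

\begin{theorem}\label{thm:spectrum}
Let $(M,T^{1,0}M)$ be a closed strictly pseudoconvex CR manifold of dimension three with a contact form $\theta$.
\begin{enumerate}
\item[(i)] $P$ has only finitely many eigenvalues in $(0,1]$.
\item[(ii)] The quotients $\Ker P/(\cO+\overline{\cO})$ and $\mathcal{K}/\cP$ are finite-dimensional.
\item[(iii)] Suppose that $M$ is not embeddable. Let $\lambda_{1}\geq\lambda_{2}\geq\dotsb$ be the eigenvalues of $\Box_{b}$ in $(0,1]$, and $\mu_{1}\leq\mu_{2}\leq\dotsb$ the negative eigenvalues of $P$. There is an integer $k\geq0$ such that, for each $0<\delta<1$ and some $C_{\delta}>0$,
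\[
\lambda_{j+k}\leq-\mu_{2j}\leq C_{\delta}\lambda_{j-k}^{1-\delta}\qquad(j>k).
\]
\end{enumerate}
\end{theorem}

Thus each small eigenvalue of $\Box_{b}$ accounts for two negative eigenvalues of $P$. The space $\mathcal{K}/\cP$ has been studied by Case, Chanillo, and Yang \cite{CCY15}. It is zero in the embeddable case, and also on the non-embeddable tubes over iterates of a convex curve \cite{HT26}. In general, however, (ii) cannot be improved.

\begin{theorem}\label{thm:kernel}
For every positive integer $N$, the three-torus carries a strictly pseudoconvex CR structure with $\dim\mathcal{K}/\cP\geq N$.
\end{theorem}

Finally, we apply Theorem \ref{thm:global} to limits of CR structures. Epstein \cite[Corollary 1]{Eps12} has deduced from his proof of the relative index conjecture that the embeddable deformations of an embeddable CR structure form a closed set in the $C^{\infty}$-topology. We show that no control of derivatives is required.

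\begin{theorem}\label{thm:closed}
Let $(M,H)$ be a closed cooriented contact three-manifold. In the space of smooth strictly pseudoconvex CR structures with underlying contact structure $H$, the embeddable ones form a closed set in the $C^{0}$-topology.
\end{theorem}

The plan of the paper is the following. Section \ref{sec:prelim} fixes the notation and states the results that we quote. Section \ref{sec:formulas} contains integral formulas for $P$. We prove the equivalence of (a)--(d) of Theorem \ref{thm:global} in Section \ref{sec:global}, and Theorem \ref{thm:local} in Section \ref{sec:local}. Section \ref{sec:spectrum} treats condition (e) together with Theorems \ref{thm:spectrum} and \ref{thm:kernel}. Theorem \ref{thm:closed} is proved in Section \ref{sec:limits}.

\section{Preliminaries}\label{sec:prelim}

Our conventions agree with those of \cite{Tak20}. Let $(M,T^{1,0}M)$ be a smooth strictly pseudoconvex CR three-manifold without boundary and $\theta$ a contact form. Write $H=\Ker\theta$, and let $J$ be the complex structure on $H$ whose $\ii$-eigenbundle is $T^{1,0}M$. We call $M$ \emph{embeddable} if it has a smooth CR embedding into some $\mathbb{C}^{n}$.

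We always take an admissible frame $(T,Z_{1},Z_{\ob})$ whose coframe $(\theta,\theta^{1},\theta^{\ob})$ satisfies $d\theta=\ii\,\theta^{1}\wedge\theta^{\ob}$, so that all indices can be written downstairs. Subscripts $0,1,\ob$ on a function, or after a comma, denote Tanaka-Webster covariant derivatives. The torsion and the scalar curvature are $A_{11}$ and $\Scal$. For a function $u$ and a $(0,1)$-form $\sigma=\sigma_{\ob}\theta^{\ob}$, we have \cite[Lemma 2.3]{Lee88}
\begin{gather}
u_{1\ob}-u_{\ob1}=\ii\,u_{0},\qquad u_{0\ob}-u_{\ob0}=A_{\ob\ob}u_{1},\label{eq:comm1}\\
\ii\,\sigma_{\ob,0}=\sigma_{\ob,1\ob}-\sigma_{\ob,\ob1}+\Scal\cdot\sigma_{\ob}.\label{eq:comm2}
\end{gather}
The $L^{2}$ inner product $\ip{\cdot}{\cdot}$ and norm $\norm{\cdot}$ refer to $\theta\wedge d\theta$. Then $\db u=u_{\ob}\theta^{\ob}$, $\db^{*}\sigma=-\sigma_{\ob,1}$, and $\Box_{b}=\db^{*}\db$.

The CR Paneitz operator is $Pu=(P_{1}u)_{,\ob}=(P_{\ob}u)_{,1}$, where
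\begin{equation}\label{eq:P1}
P_{1}u=u_{\ob11}+\ii\,A_{11}u_{\ob},\qquad P_{\ob}u=u_{1\ob\ob}-\ii\,A_{\ob\ob}u_{1}.
\end{equation}
It is real and formally self-adjoint. Hence nonnegativity may be tested on real-valued functions.

Each section $\alpha$ of $H^{*}\otimes\mathbb{C}$ has a unique extension to a one-form $\widetilde{\alpha}$ with $\theta\wedge d\widetilde{\alpha}=0$ \cite{Rum94}. The extension of $du|_{H}$ is $du$, and that of
\[
-\frac{1}{2}\,du\circ J=\frac{\ii}{2}\bigl(u_{\ob}\theta^{\ob}-u_{1}\theta^{1}\bigr)\big|_{H}
\]
is the form $\dc u$ of \cite{Tak20}. By \cite[Lemmas 3.2 and 4.1]{Tak20},
\begin{equation}\label{eq:ddc}
d\dc u=(P_{1}u)\,\theta\wedge\theta^{1}+(P_{\ob}u)\,\theta\wedge\theta^{\ob},
\end{equation}
a real-valued smooth $u$ is CR pluriharmonic exactly when $d\dc u=0$, and
\begin{equation}\label{eq:invariant}
\ip{Pu}{u}=-\int_{M}\dc u\wedge d\dc u
\end{equation}
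for real-valued $u\in C^{\infty}_{c}(M)$. In particular, $\ip{Pu}{u}$ does not depend on $\theta$.

For the rest of this section, $M$ is closed. We regard $\Box_{b}$ and $P$ as operators on $L^{2}(M)$ with their maximal domains; $\Box_{b}$ is then self-adjoint with kernel $\cO$.

\begin{theorem}[{\cite[Theorem 1.3]{BE90}, \cite{Bur79,Koh86}}]\label{thm:Kohn}
The spectrum of $\Box_{b}$ in $(0,\infty)$ is discrete in $(0,\infty)$, and consists of eigenvalues of finite multiplicity with smooth eigenfunctions. The manifold $M$ is embeddable if and only if these eigenvalues do not accumulate at $0$.
\end{theorem}

Let $W^{k}$ be the Folland-Stein space of functions, or forms, with $k$ derivatives along $H$ in $L^{2}$, and $\norm{\cdot}_{k}$ its norm. The inclusion $W^{1}\subset L^{2}$ is compact, and $\bigcap_{k}W^{k}=C^{\infty}$. Let $\Psi^{m}_{H}$ be the class of Heisenberg pseudodifferential operators of order $m$. These operators are pseudolocal and map $W^{k+m}$ continuously to $W^{k}$; see \cite{BG88,Pon08}. We write $A\sim B$ when $A-B$ is smoothing.

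\begin{theorem}[{\cite[Proposition 25.4, Corollaries 25.64 and 25.67]{BG88}}]\label{thm:BG}
There are $S\in\Psi^{0}_{H}$ and $N\in\Psi^{-2}_{H}$ with
\[
\Box_{b}N+S\sim N\Box_{b}+S\sim I,\qquad S\sim S^{*},\qquad\db S\sim0.
\]
\end{theorem}

Taking adjoints gives $S\db^{*}\sim0$. Therefore
\begin{equation}\label{eq:parametrix}
\db\sim\db N\Box_{b},\qquad\db^{*}\sim\Box_{b}N\db^{*},\qquad\Box_{b}\sim N\Box_{b}^{2}.
\end{equation}
The next theorem is needed only in Section \ref{sec:spectrum}. For an operator $A$, we set $\overline{A}u=\overline{A\overline{u}}$.

\begin{theorem}[{\cite[Theorems 1.1, 1.2, and Section 4]{Tak24}, \cite[Theorem 1.2]{Tak26}}]\label{thm:Takeuchi}
The operator $P$ is self-adjoint and bounded below. Its nonzero spectrum is discrete in $\mathbb{R}\setminus\{0\}$, and consists of eigenvalues of finite multiplicity with smooth eigenfunctions. Its spectral projection for $[-1,1]$ differs from $S+\overline{S}$ by an element of $\Psi^{-1}_{H}$, and hence by a compact operator.
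\end{theorem}

\section{Integral formulas for the CR Paneitz operator}\label{sec:formulas}

For a compactly supported $(0,1)$-form $\sigma$, set
\[
\cE(\sigma)=\int_{M}\bigl(\abs{\sigma_{\ob,1}}^{2}+\abs{\sigma_{\ob,\ob}}^{2}+\Scal\cdot\abs{\sigma_{\ob}}^{2}\bigr)\vol.
\]
The identity \eqref{eq:Bochner} below is the integrated form of \cite[Proposition 2.1]{CCY12}. We include the short proof.

\begin{lemma}\label{lem:Bochner}
For $u,v\in C^{\infty}_{c}(M)$,
\begin{gather}
P_{\ob}u=2u_{\ob1\ob}-u_{\ob\ob1}+\Scal\cdot u_{\ob},\label{eq:Pbar}\\
\ip{Pu}{u}=3\norm{\Box_{b}u}^{2}-\cE(\db u),\label{eq:Bochner}\\
\ip{Pu}{\overline{v}}=\int_{M}\bigl((\Box_{b}u)(\Box_{b}v)-\ii\,A_{11}u_{\ob}v_{\ob}\bigr)\vol.\label{eq:cross}
\end{gather}
\end{lemma}

\begin{proof}
From \eqref{eq:comm1} and \eqref{eq:P1}, we get $P_{\ob}u=u_{\ob1\ob}+\ii\,u_{\ob0}$. Substituting \eqref{eq:comm2} with $\sigma=\db u$ gives \eqref{eq:Pbar}. Integrating by parts twice,
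\[
\ip{Pu}{u}=-\int_{M}(P_{\ob}u)\overline{u_{\ob}}\vol
=\int_{M}\bigl(2\abs{u_{\ob1}}^{2}-\abs{u_{\ob\ob}}^{2}-\Scal\cdot\abs{u_{\ob}}^{2}\bigr)\vol,
\]
which is \eqref{eq:Bochner}. Similarly, $\ip{Pu}{\overline{v}}=-\int_{M}(P_{1}u)v_{\ob}\vol$, and one more integration by parts gives \eqref{eq:cross}.
\end{proof}

By \eqref{eq:P1} and \eqref{eq:Pbar}, both $P_{1}$ and $P_{\ob}$ factor through $\db$. This has the following consequence.

\begin{lemma}\label{lem:index}
If $P$ has finite Morse index on an open set $U$, then there is $C\geq0$ such that $\ip{Pu}{u}\geq-C\norm{\db u}^{2}$ for all $u\in C^{\infty}_{c}(U)$.
\end{lemma}

\begin{proof}
Let $n$ be the index, and choose $\phi_{1},\dots,\phi_{n}\in C^{\infty}_{c}(U)$ with $\ip{P\phi_{i}}{\phi_{j}}=-\delta_{ij}$. The function $u'=u+\sum_{i}\ip{Pu}{\phi_{i}}\phi_{i}$ satisfies $\ip{Pu'}{\phi_{j}}=0$ for all $j$, so $\ip{Pu'}{u'}\geq0$ by the maximality of $n$. Hence $\ip{Pu}{u}\geq-\sum_{i}\abs{\ip{Pu}{\phi_{i}}}^{2}$. It remains to note that
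\[
\abs{\ip{Pu}{\phi_{i}}}=\abs{\ip{u}{P\phi_{i}}}
=\Bigl\lvert\int_{M}u_{\ob}\,\overline{P_{\ob}\phi_{i}}\vol\Bigr\rvert
\leq\norm{P_{\ob}\phi_{i}}\,\norm{\db u}.\qedhere
\]
\end{proof}

The following compactness property will replace the positivity of $\Scal$.

\begin{lemma}\label{lem:compact}
Let $M$ be closed. If smooth $(0,1)$-forms $\sigma_{n}$ with $\norm{\sigma_{n}}=1$ converge weakly to $0$ in $L^{2}$, then $\cE(\sigma_{n})\to+\infty$.
\end{lemma}

\begin{proof}
Otherwise $\cE$ is bounded above on a subsequence. As $\Scal$ is bounded, this subsequence is bounded in $W^{1}$, and so it converges to $0$ in the $L^{2}$ norm. This contradicts $\norm{\sigma_{n}}=1$.
\end{proof}

\section{Global embeddability}\label{sec:global}

In this section, $M$ is closed. For $0<\varepsilon\leq1$, let $E_{\varepsilon}\subset C^{\infty}(M)$ be the space of finite linear combinations of eigenfunctions of $\Box_{b}$ with eigenvalues in $(0,\varepsilon]$. Note that $\db$ is injective on $E_{\varepsilon}$, and that $\norm{\Box_{b}f}\leq\norm{\db f}$ for $f\in E_{\varepsilon}$.

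\begin{proposition}\label{prop:negative}
For every $\Lambda>0$, there is $0<\varepsilon\leq1$ such that
\begin{equation}\label{eq:negative}
\ip{P(f+\overline{h})}{f+\overline{h}}\leq-\Lambda\bigl(\norm{\db f}^{2}+\norm{\db h}^{2}\bigr)\qquad(f,h\in E_{\varepsilon}).
\end{equation}
\end{proposition}

\begin{proof}
Set $a=\max\abs{A_{11}}$ and $\Lambda'=\Lambda+4+a$. We claim that, for some $\varepsilon$,
\begin{equation}\label{eq:large}
\cE(\db f)\geq\Lambda'\norm{\db f}^{2}\qquad(f\in E_{\varepsilon}).
\end{equation}
If not, we can choose successively $f_{n}\in E_{\varepsilon_{n}}$ with $\norm{\db f_{n}}=1$ and $\cE(\db f_{n})<\Lambda'$, where $\varepsilon_{n+1}$ is smaller than every eigenvalue occurring in $f_{n}$. Then $\ip{\db f_{m}}{\db f_{n}}=\ip{\Box_{b}f_{m}}{f_{n}}=0$ for $m\neq n$. An orthonormal sequence converges weakly to $0$, so this contradicts Lemma \ref{lem:compact}.

Let $f,h\in E_{\varepsilon}$. By \eqref{eq:Bochner} and \eqref{eq:large},
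\[
\ip{Pf}{f}\leq(3-\Lambda')\norm{\db f}^{2},\qquad
\ip{P\overline{h}}{\overline{h}}=\ip{Ph}{h}\leq(3-\Lambda')\norm{\db h}^{2}.
\]
By \eqref{eq:cross}, $2\abs{\ip{Pf}{\overline{h}}}\leq(1+a)(\norm{\db f}^{2}+\norm{\db h}^{2})$. Adding these gives \eqref{eq:negative}.
\end{proof}

\begin{proof}[Proof of the equivalence of (a)--(d) in Theorem \ref{thm:global}]
The implication from (a) to (b) is \cite[Theorem 1.1]{Tak20}. Clearly (b) implies (c), and (c) implies (d) by Lemma \ref{lem:index}. Assume (d), and apply Proposition \ref{prop:negative} with $\Lambda=C+1$ and $h=0$. We obtain $\db f=0$ for all $f\in E_{\varepsilon}$, that is, $E_{\varepsilon}=0$. Thus $M$ is embeddable by Theorem \ref{thm:Kohn}.
\end{proof}

\section{Local embeddability}\label{sec:local}

Fix $p\in M$. By Darboux's theorem, a neighborhood of $p$ can be identified with an open subset of $S^{3}$ so that $\theta$ becomes the standard contact form. The CR structure is then given by a Beltrami coefficient of modulus less than one relative to the standard CR structure. Multiplying this coefficient by a cut-off function, we obtain a strictly pseudoconvex CR structure on $S^{3}$ that agrees with the given one near $p$. All conditions in Theorem \ref{thm:local} pass to smaller neighborhoods, so we may and do assume that $M$ is closed.

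We begin with formal solutions. Call a smooth function or form \emph{flat} if it vanishes to infinite order at $p$.

\begin{lemma}\label{lem:formal}
Near $p$, there are a smooth embedding $\zeta=(\zeta^{1},\zeta^{2})$ into $\mathbb{C}^{2}$ with $\zeta(p)=0$ and a smooth $(0,1)$-form $\beta$ with $\beta(p)\neq0$ such that $\db\zeta^{1}$, $\db\zeta^{2}$, and $\db^{*}\beta$ are flat, and $\Re\zeta^{2}\geq c\abs{\zeta}^{2}$ for some $c>0$.
\end{lemma}

\begin{proof}
Take real coordinates $(x^{1},x^{2},x^{3})$ centered at $p$ with $Z_{1}x^{1}\neq0$. Each of the equations $\db\zeta^{j}=0$ and $\db^{*}\beta=0$ can be solved for the $x^{1}$-derivative of the unknown. Hence it has a formal power series solution with any prescribed restriction to $\{x^{1}=0\}$. We prescribe $\zeta^{1}=x^{2}$, $\zeta^{2}=x^{3}$, and $\beta_{\ob}=1$, and apply Borel's lemma.

At $p$, the common kernel of $d\zeta^{1}$ and $d\zeta^{2}$ is $\mathbb{C}Z_{\ob}$, which contains no nonzero real vector. Thus $\zeta$ embeds a neighborhood of $p$ as a real hypersurface. The induced CR structure agrees with the given one to infinite order at $p$, so the hypersurface is strictly pseudoconvex at $0$. After a local biholomorphism fixing $0$, it is strictly convex, tangent to $\{\Re\zeta^{2}=0\}$ at $0$, and contained in $\{\Re\zeta^{2}\geq0\}$. This change preserves the flatness of $\db\zeta^{j}$.
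\end{proof}

Condition (d) allows us to correct approximate solutions of $\db^{*}\tau=0$. We write $j\sigma$ for the one-jet of $\sigma$ at $p$, and fix a norm on the finite-dimensional space of such jets.

\begin{proposition}\label{prop:correct}
Assume (d) of Theorem \ref{thm:local}. There are a neighborhood $V$ of $p$, an integer $m$, and $C_{0}>0$ with the following property. For every smooth $(0,1)$-form $\sigma$ with compact support in $V$, there is a smooth $(0,1)$-form $\tau$ on $V$ such that
\begin{equation}\label{eq:correct}
\db^{*}\tau=0,\qquad\abs{j\sigma-j\tau}\leq C_{0}\bigl(\norm{\db^{*}\sigma}_{C^{m}}+\norm{\sigma}\bigr).
\end{equation}
\end{proposition}

\begin{proof}
Forms of unit norm whose supports shrink to $p$ converge weakly to $0$. By Lemma \ref{lem:compact}, there is thus a neighborhood $V\subset U$ of $p$ such that $\cE(\sigma)\geq(C+3)\norm{\sigma}^{2}$ for all $\sigma$ supported in $V$. Together with (d) and \eqref{eq:Bochner}, this gives
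\[
\norm{\db u}\leq\norm{\Box_{b}u}\qquad(u\in C^{\infty}_{c}(V)).
\]
Given $\sigma$, the functional $\Box_{b}u\mapsto\ip{\db u}{\sigma}$ on $\Box_{b}C^{\infty}_{c}(V)$ is therefore well defined and of norm at most $\norm{\sigma}$. The Riesz representation theorem provides $w\in L^{2}(V)$ with
\[
\Box_{b}w=\db^{*}\sigma\ \text{ on }V,\qquad\norm{w}\leq\norm{\sigma}.
\]
Set $\tau=\sigma-\db w$, so that $\db^{*}\tau=0$ on $V$ in the sense of distributions.

Extend $w$ by zero to $M$. Let $\chi,\chi'\in C^{\infty}_{c}(V)$, with $\chi'=1$ near the support of $\chi$. By \eqref{eq:parametrix} and the pseudolocality of $N$, the operator $K=\chi\db-\chi\db N\chi'\Box_{b}$ is smoothing, and
\[
\chi\db w=\chi\db N\chi'\db^{*}\sigma+Kw.
\]
Since $\chi$ is arbitrary, $\db w$ is smooth on $V$. Now fix $\chi$ equal to $1$ near $p$. The operator $\chi\db N\chi'$ is continuous on $C^{\infty}$, and $K$ is continuous from $L^{2}$ to $C^{1}$. This yields the estimate in \eqref{eq:correct}.
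\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:local}]
Assume (a). In suitable holomorphic coordinates $z$ centered at the image of $p$, the hypersurface has a local defining function $r$ with positive definite real Hessian. Let $r_{2}$ be the second-order Taylor polynomial of $r$ at $0$, and $\chi$ a cut-off function equal to $1$ near $0$. For small $\delta>0$, the function $r_{2}+\chi(z/\delta)(r-r_{2})$ is uniformly convex on $\mathbb{C}^{2}$. Its zero set is a closed strictly pseudoconvex hypersurface that contains a neighborhood of $p$. Hence (b) follows from \cite[Theorem 1.1]{Tak20}. As before, (b) implies (c), and (c) implies (d) by Lemma \ref{lem:index}.

Assume (d). Let $V$ be as in Proposition \ref{prop:correct}, and $\zeta$ and $\beta$ as in Lemma \ref{lem:formal}. After cutting off, $\beta$ has compact support in the intersection of $V$ and the domain of $\zeta$. Let $\mathcal{J}$ be the vector space of the jets $j\tau$ of smooth solutions of $\db^{*}\tau=0$ on $V$. Let $\eta$ be one of the forms $\beta$, $\overline{\zeta^{1}}\beta$, $\overline{\zeta^{2}}\beta$. We claim that $j\eta\in\mathcal{J}$.

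For a function $g$ and a $(0,1)$-form $\sigma$,
\begin{equation}\label{eq:Leibniz}
\db^{*}(g\sigma)=g\,\db^{*}\sigma-(Z_{1}g)\sigma_{\ob}.
\end{equation}
Since $Z_{1}\overline{\zeta^{j}}$ is flat, so is $\db^{*}\eta$. Set $\sigma_{t}=\exp(-t\overline{\zeta^{2}})\eta$ for $t\geq1$. Then $\db^{*}\sigma_{t}=\exp(-t\overline{\zeta^{2}})(a+tb)$, where $a$ and $b$ are flat and independent of $t$. For every $l$, we therefore have
\[
\norm{\db^{*}\sigma_{t}}_{C^{m}}\leq C_{l}\,t^{m+1}\sup_{\zeta}\abs{\zeta}^{2l}e^{-ct\abs{\zeta}^{2}}=O(t^{m+1-l}).
\]
Moreover, $\norm{\sigma_{t}}\to0$ as $t\to\infty$. By \eqref{eq:correct}, the class of
\[
j\sigma_{t}=j\eta-t\,j(\overline{\zeta^{2}}\eta)
\]
modulo $\mathcal{J}$ tends to $0$. An affine function of $t$ that tends to $0$ vanishes identically, and the claim follows.

We thus have solutions $\tau_{0},\tau_{1},\tau_{2}$ of $\db^{*}\tau=0$ with the same one-jets at $p$ as $\beta$, $\overline{\zeta^{1}}\beta$, $\overline{\zeta^{2}}\beta$. Since $\tau_{0}(p)\neq0$, we can write $\tau_{i}=\overline{F^{i}}\tau_{0}$ near $p$ for $i=1,2$. By \eqref{eq:Leibniz}, $F^{1}$ and $F^{2}$ are CR holomorphic. They satisfy $dF^{i}=d\zeta^{i}$ at $p$, so $(F^{1},F^{2})$ embeds a neighborhood of $p$ into $\mathbb{C}^{2}$.
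\end{proof}

\section{Spectrum and kernel of the CR Paneitz operator}\label{sec:spectrum}

Let $M$ be closed, and fix $\varepsilon$ as in Proposition \ref{prop:negative} for $\Lambda=2$. Let $S_{\varepsilon}$ be the spectral projection of $\Box_{b}$ for $[0,\varepsilon]$. Its range $\cH$ is the closure of $\cO+E_{\varepsilon}$.

\begin{lemma}\label{lem:low}
The operator $S_{\varepsilon}-S$ is compact, and $\db\colon\cH\to W^{l}$ is bounded for every $l$.
\end{lemma}

\begin{proof}
Since $I-S\sim N\Box_{b}$ and $\Box_{b}S_{\varepsilon}$ is bounded, $(I-S)S_{\varepsilon}$ is compact. Since $\Box_{b}S\sim0$ and $\Box_{b}$ has a bounded inverse on $\cH^{\perp}$, the operator $(I-S_{\varepsilon})S$ is compact. Taking the adjoint shows that $S(I-S_{\varepsilon})$ is compact. Hence so is $S_{\varepsilon}-S=(I-S)S_{\varepsilon}-S(I-S_{\varepsilon})$. Next, \eqref{eq:parametrix} gives $\db\sim\db N^{n}\Box_{b}^{n}$ for every $n\geq1$. Here $\Box_{b}^{n}$ is bounded on $\cH$, and $\db N^{n}$ has order $1-2n$. This proves the second assertion.
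\end{proof}

As $P$ factors through $\db$, we have $\norm{Pf}\leq C\norm{\db f}_{3}$ for $f\in\cH$. In particular, $P$ is defined and bounded on $\cH$ and on $\overline{\cH}=\{\overline{h}\mid h\in\cH\}$, and it annihilates $\cO+\overline{\cO}$. By self-adjointness and continuity, \eqref{eq:negative} and the bounds given by Lemma \ref{lem:Bochner} extend from $E_{\varepsilon}$ to $\cH$. That is, for $f,h\in\cH$ and $u=f+\overline{h}$,
\begin{equation}\label{eq:two-sided}
\begin{gathered}
\ip{Pu}{u}\leq-2\bigl(\norm{\db f}^{2}+\norm{\db h}^{2}\bigr),\\
\abs{\ip{Pu}{u}}+\norm{Pu}^{2}\leq C\bigl(\norm{\db f}_{3}^{2}+\norm{\db h}_{3}^{2}\bigr).
\end{gathered}
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm:spectrum}]
Let $\pi$ be the spectral projection of $P$ for $(-\infty,1]$. By Theorem \ref{thm:Takeuchi} and Lemma \ref{lem:low}, $\pi-S_{\varepsilon}-\overline{S}_{\varepsilon}$ is compact. Consider the bounded operator
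\[
\Phi\colon\cH\oplus\overline{\cH}\to\Ran\pi,\qquad(f,\overline{h})\mapsto\pi(f+\overline{h}).
\]
Its range contains that of $\pi(S_{\varepsilon}+\overline{S}_{\varepsilon})|_{\Ran\pi}$, which is a compact perturbation of the identity. Hence $\Ran\Phi$ is closed and of finite codimension $d$ in $\Ran\pi$. Since $0\leq t\leq t^{2}$ for $t>1$, the spectral theorem gives
\begin{equation}\label{eq:projection}
\ip{Pu}{u}-\norm{Pu}^{2}\leq\ip{P\pi u}{\pi u}\leq\ip{Pu}{u}\qquad(u\in\cH+\overline{\cH}).
\end{equation}

(i) By \eqref{eq:two-sided} and \eqref{eq:projection}, $P$ is nonpositive on $\Ran\Phi$. Thus it has at most $d$ eigenvalues in $(0,1]$.

(ii) Suppose that $\pi(f+\overline{h})\in\Ker P$. The same inequalities force $\db f=\db h=0$, and then $\pi(f+\overline{h})=f+\overline{h}$. Therefore $\Ker P\cap\Ran\Phi=\cO+\overline{\cO}$, and this space has codimension at most $d$ in $\Ker P$. By \eqref{eq:P1} and \eqref{eq:Pbar}, $P_{1}$ and $P_{\ob}$ annihilate $\cO$ in the sense of distributions, and by conjugation they annihilate $\overline{\cO}$. Hence $\mathcal{K}\cap(\cO+\overline{\cO})\subset\cP$, and $\mathcal{K}/\cP$ is finite-dimensional.

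(iii) Let $\varphi_{1},\varphi_{2},\dots$ be orthonormal eigenfunctions for $\lambda_{1},\lambda_{2},\dotsc$. Choose $k\geq d$ with $\lambda_{k+1}\leq\varepsilon$. If $f$ and $h$ lie in the span of $\varphi_{k+1},\dots,\varphi_{k+j}$, then $u=f+\overline{h}$ satisfies
\[
\ip{Pu}{u}\leq-2\lambda_{j+k}\bigl(\norm{f}^{2}+\norm{h}^{2}\bigr)\leq-\lambda_{j+k}\norm{u}^{2}.
\]
The first inequality also shows that these $u$ form a space of dimension $2j$. The min-max principle yields $\mu_{2j}\leq-\lambda_{j+k}$.

For the other bound, take a bounded linear right inverse $w\mapsto(f,\overline{h})$ of $\Phi$ on $\Ran\Phi$, and set $i=j-k-1$. The conditions $f,h\perp\varphi_{1},\dots,\varphi_{i}$ define a subspace $Y$ of $\Ran\Phi$ whose codimension in $\Ran\pi$ is at most $d+2i<2j$. For $w\in Y$, we have $\norm{\db f}^{2}\leq\lambda_{j-k}\norm{f}^{2}$. Interpolation and Lemma \ref{lem:low}, with an integer $l\geq3/\delta$, give
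\[
\norm{\db f}_{3}^{2}\leq C\norm{\db f}^{2-2\delta}\norm{\db f}_{l}^{2\delta}\leq C'\lambda_{j-k}^{1-\delta}\norm{w}^{2},
\]
and likewise for $h$. By \eqref{eq:two-sided} and \eqref{eq:projection}, $\ip{Pw}{w}\geq-C_{\delta}\lambda_{j-k}^{1-\delta}\norm{w}^{2}$ on $Y$, with $C_{\delta}$ independent of $j$. The min-max principle now gives $\mu_{2j}\geq-C_{\delta}\lambda_{j-k}^{1-\delta}$.
\end{proof}

\begin{proof}[End of the proof of Theorem \ref{thm:global}]
A self-adjoint operator has closed range exactly when its nonzero spectrum stays away from $0$. If $M$ is embeddable, this holds for $P$ by (b) and Theorem \ref{thm:spectrum}(i). If $M$ is not embeddable, then $\lambda_{j}\to0$, and the negative eigenvalues of $P$ accumulate at $0$ by Theorem \ref{thm:spectrum}(iii). Thus (a) and (e) are equivalent.
\end{proof}

Our examples with large kernel are tubes over closed plane curves, a class considered in \cite{Bar88,HT26}.

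\begin{proof}[Proof of Theorem \ref{thm:kernel}]
We first construct a smooth curve $\gamma=(\gamma_{1},\gamma_{2})\colon\mathbb{R}/2\pi\mathbb{Z}\to\mathbb{R}^{2}$ with
\begin{equation}\label{eq:curve}
\gamma_{1}'\gamma_{2}''-\gamma_{2}'\gamma_{1}''>0,\qquad\int_{0}^{2\pi}e^{-2m\gamma_{1}}\gamma_{2}'\,ds=0\quad(1\leq m\leq N).
\end{equation}
The derivatives of the functions $e^{-2m\cos s}$, $1\leq m\leq N$, are linearly independent. Hence there are real-valued smooth periodic functions $\psi_{1},\dots,\psi_{N}$ with $\int_{0}^{2\pi}e^{-2m\cos s}\psi_{l}'\,ds=\delta_{ml}$. For a large integer $n$, set $r=n^{-2/3}$ and
\[
\gamma_{1}=\cos s+r\cos ns,\qquad\gamma_{2}=r\sin ns+\sum_{l=1}^{N}t_{l}\psi_{l}.
\]
The integrals in \eqref{eq:curve} equal $b_{m}+\sum_{l}a_{ml}t_{l}$. As $n\to\infty$, we have $a_{ml}\to\delta_{ml}$ and
\[
b_{m}=rn\int_{0}^{2\pi}e^{-2m\cos s}\cos ns\,ds+O(r^{2}n)\to0,
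\]
because the Fourier coefficients of a smooth function decay rapidly. So the integrals vanish for a choice of $t_{l}$ tending to $0$. For this choice, $\gamma_{1}'\gamma_{2}''-\gamma_{2}'\gamma_{1}''=r^{2}n^{3}+O(rn^{2})$, which is positive for large $n$ since $rn\to\infty$.

Let $M=(\mathbb{R}/2\pi\mathbb{Z})^{3}$ with coordinates $(s,y^{1},y^{2})$, and immerse it in $\mathbb{C}^{2}/2\pi\ii\,\mathbb{Z}^{2}$ by $z^{j}=\gamma_{j}(s)+\ii\,y^{j}$. The induced CR structure is strictly pseudoconvex because $\gamma$ has nonvanishing curvature. By \eqref{eq:curve},
\[
u_{m}=e^{mz^{1}}\int_{0}^{s}e^{-2m\gamma_{1}}\gamma_{2}'\,ds\qquad(1\leq m\leq N)
\]
is a smooth function on $M$. Set $\beta_{m}=\frac{1}{2}e^{-m\overline{z}^{1}}d\overline{z}^{2}$. Since $2\gamma_{j}=z^{j}+\overline{z}^{j}$, the forms $du_{m}$ and $\beta_{m}$ agree on $T^{0,1}M$, while $\beta_{m}$ vanishes on $T^{1,0}M$. Thus $\ii\,(\beta_{m}-\frac{1}{2}du_{m})$ and $\dc u_{m}$ agree on $H$. Moreover,
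\[
d\beta_{m}=-\frac{m}{2}e^{-m\overline{z}^{1}}d\overline{z}^{1}\wedge d\overline{z}^{2}
\]
is a nowhere-vanishing multiple of $\theta\wedge\theta^{\ob}$. The uniqueness of the extension $\widetilde{\alpha}$ gives $\dc u_{m}=\ii\,(\beta_{m}-\frac{1}{2}du_{m})$, and so $d\dc u_{m}=\ii\,d\beta_{m}$. Comparing with \eqref{eq:ddc}, we find $P_{1}u_{m}=0$, and hence $Pu_{m}=0$. The forms $d\beta_{1},\dots,d\beta_{N}$ are linearly independent, so $u_{1},\dots,u_{N}$ are linearly independent in $(\mathcal{K}/\cP)\otimes\mathbb{C}$.
\end{proof}

\section{Uniform limits of embeddable CR structures}\label{sec:limits}

Let $M$ be closed. For real sections $\alpha$ and $\beta$ of $H^{*}$, set
\[
\cB(\alpha,\beta)=-\int_{M}\widetilde{\alpha}\wedge d\widetilde{\beta},\qquad\cB(\alpha)=\cB(\alpha,\alpha).
\]
This is the symmetric bilinear form associated with the second-order operator in the Rumin complex \cite{Rum94}, and it does not involve the CR structure. Let $J'$ be any strictly pseudoconvex CR structure on $H$, with CR Paneitz operator $P'$. By \eqref{eq:invariant} and Stokes' theorem,
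\begin{equation}\label{eq:BP}
\cB(dw|_{H}-dv\circ J')=4\ip{P'v}{v}
\end{equation}
for all real-valued smooth $v$ and $w$. In what follows, types of forms, norms, and $\db$ refer to a fixed CR structure $J$.

\begin{lemma}\label{lem:B}
The form $\cB$ extends continuously to $W^{1}$, and
\[
\cB(\sigma+\overline{\sigma})\leq8\norm{\db^{*}\sigma}^{2}+C\norm{\sigma}^{2}
\]
for every $(0,1)$-form $\sigma\in W^{1}$. For fixed smooth $\alpha$, one has $\abs{\cB(\beta,\alpha)}\leq C_{\alpha}\norm{\beta}$.
\end{lemma}

\begin{proof}
The last assertion holds because $\theta\wedge d\widetilde{\alpha}=0$. For smooth $\sigma$ and $\alpha=\sigma+\overline{\sigma}$, the structure equations give $\widetilde{\alpha}=\sigma+\overline{\sigma}+\lambda\theta$ with $\lambda=-2\Im\sigma_{\ob,1}$, and
\[
d\widetilde{\alpha}=2\Re\bigl[(\sigma_{\ob,0}+A_{\ob\ob}\overline{\sigma_{\ob}}-\lambda_{\ob})\,\theta\wedge\theta^{\ob}\bigr].
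\]
Using \eqref{eq:comm2} and integrating by parts, we obtain
\begin{align*}
\cB(\alpha)&=-2\Re\int_{M}\ii\,\overline{\sigma_{\ob}}\,(\sigma_{\ob,0}+A_{\ob\ob}\overline{\sigma_{\ob}}-\lambda_{\ob})\vol\\
&=4\norm{\db^{*}\sigma}^{2}-2\cE(\sigma)+2\Re\int_{M}\ii\,A_{11}\sigma_{\ob}^{2}\vol+\norm{\lambda}^{2}.
\end{align*}
The lemma follows since $\norm{\lambda}\leq2\norm{\db^{*}\sigma}$ and $\cE(\sigma)\geq(\min\Scal)\norm{\sigma}^{2}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:closed}]
Let $J$ be non-embeddable. We show that a smooth $J'$ is non-embeddable whenever $\delta=\sup\abs{J'-J}$ is small enough. The constants $C$ below do not depend on $J'$.

By Theorem \ref{thm:global}, there is a real-valued smooth $u$ with $\ip{Pu}{u}<0$. Set $\alpha_{0}=-du\circ J$. Its $(0,1)$-part is $\ii\,\db u$, and $\cB(\alpha_{0})<0$ by \eqref{eq:BP}. For real-valued $v$ and $w$, the $(0,1)$-part of $dw|_{H}-dv\circ J'$ is
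\begin{equation}\label{eq:01part}
\db(w+\ii\,v)+\kappa v,\qquad\kappa v=\bigl(dv\circ(J-J')\bigr)\big|_{T^{0,1}M}.
\end{equation}
We have $\norm{\kappa v}\leq C\delta\norm{v}_{1}$ and $\norm{\kappa v}_{1}\leq C\delta\norm{v}_{2}+C(J')\norm{v}_{1}$.

Set $G=N\db^{*}\in\Psi^{-1}_{H}$ and $\Pi=I-\db G\in\Psi^{0}_{H}$. By \eqref{eq:parametrix}, $\db^{*}\Pi$ is smoothing. If $\delta$ is small, the real-linear operator $R\tau=\kappa(\Im G\tau)$ on $(0,1)$-forms satisfies
\[
\norm{R\tau}\leq\tfrac{1}{4}\norm{\tau},\qquad\norm{R\tau}_{1}\leq\tfrac{1}{4}\norm{\tau}_{1}+C'\norm{\tau},
\]
where only $C'$ depends on $J'$. By induction, $\norm{R^{n}\tau}_{1}\leq4^{-n}(\norm{\tau}_{1}+4nC'\norm{\tau})$. Hence the Neumann series
\[
\tau=-\sum_{n=0}^{\infty}(-R)^{n}\kappa u
\]
converges in $W^{1}$. Its sum satisfies $\tau+R\tau+\kappa u=0$ and $\norm{\tau}\leq C\delta$.

Define real-valued $v,w\in W^{2}$ by $w+\ii\,v=\ii\,u+G\tau$, and set $\alpha=dw|_{H}-dv\circ J'$. By \eqref{eq:01part}, the $(0,1)$-part of $\alpha$ is
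\[
\ii\,\db u+\db G\tau+\kappa u+R\tau=\ii\,\db u-\Pi\tau.
\]
In other words, $\alpha=\alpha_{0}-(\Pi\tau+\overline{\Pi\tau})$. Since $\norm{\Pi\tau}+\norm{\db^{*}\Pi\tau}\leq C\delta$, Lemma \ref{lem:B} gives
\[
\cB(\alpha)\leq\cB(\alpha_{0})+C\delta+C\delta^{2},
\]
which is negative for small $\delta$. Approximating $v$ and $w$ in $W^{2}$ by smooth functions, we conclude from \eqref{eq:BP} that $P'$ is not nonnegative. Therefore $J'$ is not embeddable.
\end{proof}

\begin{thebibliography}{CMY17}

\bibitem[Bar88]{Bar88} D. E. Barrett, \emph{A remark on the global embedding problem for three-dimensional CR manifolds}, Proc. Amer. Math. Soc. \textbf{102} (1988), 888--892.

\bibitem[BG88]{BG88} R. Beals and P. Greiner, \emph{Calculus on Heisenberg manifolds}, Ann. of Math. Stud., vol. 119, Princeton University Press, 1988.

\bibitem[BdM75]{BdM75} L. Boutet de Monvel, \emph{Int\'egration des \'equations de Cauchy-Riemann induites formelles}, S\'eminaire Goulaouic-Lions-Schwartz 1974--1975, Exp. No. 9.

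\bibitem[Bur79]{Bur79} D. M. Burns, \emph{Global behavior of some tangential Cauchy-Riemann equations}, Partial differential equations and geometry (Park City, 1977), Dekker, 1979, 51--56.

\bibitem[BE90]{BE90} D. M. Burns and C. L. Epstein, \emph{Embeddability for three-dimensional CR-manifolds}, J. Amer. Math. Soc. \textbf{3} (1990), 809--841.

\bibitem[CCY15]{CCY15} J. S. Case, S. Chanillo, and P. Yang, \emph{A remark on the kernel of the CR Paneitz operator}, Nonlinear Anal. \textbf{126} (2015), 153--158.

\bibitem[CCY12]{CCY12} S. Chanillo, H.-L. Chiu, and P. Yang, \emph{Embeddability for 3-dimensional Cauchy-Riemann manifolds and CR Yamabe invariants}, Duke Math. J. \textbf{161} (2012), 2909--2921.

\bibitem[CMY17]{CMY17} J.-H. Cheng, A. Malchiodi, and P. Yang, \emph{A positive mass theorem in three dimensional Cauchy-Riemann geometry}, Adv. Math. \textbf{308} (2017), 276--347.

\bibitem[Eps12]{Eps12} C. L. Epstein, \emph{Subelliptic $\mathrm{Spin}_{\mathbb{C}}$ Dirac operators, IV. Proof of the relative index conjecture}, arXiv:1203.5456.

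\bibitem[HT26]{HT26} P. T. Ho and Y. Takeuchi, \emph{Non-embeddable torus and CR Paneitz operator}, arXiv:2606.24508.

\bibitem[Hsi15]{Hsi15} C.-Y. Hsiao, \emph{On CR Paneitz operators and CR pluriharmonic functions}, Math. Ann. \textbf{362} (2015), 903--929.

\bibitem[Jac87]{Jac87} H. Jacobowitz, \emph{The canonical bundle and realizable CR hypersurfaces}, Pacific J. Math. \textbf{127} (1987), 91--101.

\bibitem[JT82]{JT82} H. Jacobowitz and F. Tr\`eves, \emph{Non-realizable CR structures}, Invent. Math. \textbf{66} (1982), 231--249.

\bibitem[Koh86]{Koh86} J. J. Kohn, \emph{The range of the tangential Cauchy-Riemann operator}, Duke Math. J. \textbf{53} (1986), 525--545.

\bibitem[Lee88]{Lee88} J. M. Lee, \emph{Pseudo-Einstein structures on CR manifolds}, Amer. J. Math. \textbf{110} (1988), 157--178.

\bibitem[Nir74]{Nir74} L. Nirenberg, \emph{On a question of Hans Lewy}, Russian Math. Surveys \textbf{29} (1974), no. 2, 251--262.

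\bibitem[Pon08]{Pon08} R. S. Ponge, \emph{Heisenberg calculus and spectral theory of hypoelliptic operators on Heisenberg manifolds}, Mem. Amer. Math. Soc. \textbf{194} (2008), no. 906.

\bibitem[Rum94]{Rum94} M. Rumin, \emph{Formes diff\'erentielles sur les vari\'et\'es de contact}, J. Differential Geom. \textbf{39} (1994), 281--330.

\bibitem[Tak20]{Tak20} Y. Takeuchi, \emph{Nonnegativity of the CR Paneitz operator for embeddable CR manifolds}, Duke Math. J. \textbf{169} (2020), 3417--3438.

\bibitem[Tak24]{Tak24} Y. Takeuchi, \emph{CR Paneitz operator on non-embeddable CR manifolds}, arXiv:2407.16185.

\bibitem[Tak25]{Tak25} Y. Takeuchi, \emph{CR Paneitz operator and embeddability}, arXiv:2506.19215.

\bibitem[Tak26]{Tak26} Y. Takeuchi, \emph{Lower bounds for the critical CR GJMS operator}, arXiv:2609.26371.

\end{thebibliography}

\end{document}
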